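\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

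\title[The large deviation principle for zeros of sections]
{The large deviation principle for zeros of holomorphic sections
and exact hole probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a large deviation principle, at speed $p^{m+1}$, for the zeros of
Gaussian holomorphic sections of the $p$-th power of a positive line bundle on a
complete manifold of any dimension $m$. On compact manifolds and on punctured
Riemann surfaces we find the exact exponential rates of overcrowding, of
undercrowding, and of the hole probability of an arbitrary compact set, and we
show that the zeros equidistribute on the hole event. A hole at a cusp has
probability $\exp(-\deg(L)\,p^2\log p+O(p^2))$. The rates are the same for a
large class of non-Gaussian coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Zeros of random holomorphic sections}
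Let $s_p$ be a Gaussian section of the $p$-th power of a positive line bundle on
a compact manifold of dimension $m$. Shiffman, Zelditch and Zrebiec \cite{SZZ}
showed that a macroscopic excess or lack of zeros in an open set has probability
at most $\exp(-Cp^{m+1})$. Drewitz, Liu and Marinescu \cite{DLM} extended this
bound to punctured Riemann surfaces, to certain complete manifolds and to
non-Gaussian coefficients. They later treated Gaussian sections of
infinite-dimensional spaces \cite{DLM2}. These works do not identify the
constant $C$.

Much more is known for $m=1$. Zeitouni and Zelditch \cite{ZZ,Z} proved a large
deviation principle (LDP) for zeros on compact Riemann surfaces. Dinh, Ghosh and
Wu \cite{DGW} found the rate of the hole probability and the distribution of
zeros on the hole event, and Wu and Xie \cite{WX} added an error term. For the
Gaussian entire function see \cite{Ni,GN,NW}. The proofs on compact surfaces use
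the joint density of the zeros, which has no counterpart for $m\ge2$. In higher
dimension, the only exact rates we know of are those of Zhu \cite{Zhu} for
polydiscs in projective space. Marinescu and Vu list the extension of the LDP,
and of the results on the hole event, as open problems
\cite[Section 4, in particular Problem 4.14]{MV}.

In this paper we prove the LDP and determine the exact rates in every dimension.

\subsection{Geometric setting}
Let $X$ be a connected complex manifold of dimension $m$ with a smooth positive
volume form $dV$. Let $(L,h)$ be a Hermitian holomorphic line bundle with
$\omega:=c_1(L,h)>0$, and let $R^{\det}$ be the curvature of the metric induced
by $dV$ on $K_X^*$. We always assume:
\begin{itemize}
\item[(A)] $\omega$ is complete, and $iR^{\det}\ge-C\omega$ for some $C>0$.
\end{itemize}
This follows from the hypotheses of \cite[Section 1.6]{DLM}. Let $H_p$ be the
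space of holomorphic sections of $L^p$ with
$\|s\|^2=\int_X|s|^2dV<\infty$. Its dimension $d_p$ may be infinite.
The finer results concern two special cases of (A).
\begin{itemize}
\item[(C)] $X$ is compact.
\item[(P)] $X=\Sigma=\overline\Sigma\setminus D$ is a punctured Riemann surface
as in \cite{DLM}. That is, $\overline\Sigma$ is compact, $D$ consists of $N$
points, $L$ is defined on $\overline\Sigma$, and near each puncture there are a
coordinate $z$ and a frame $1$ with
\[
|1|_h^2=y:=-\log|z|^2,\qquad dV=2\pi\omega=\frac{i\,dz\wedge d\bar z}{|z|^2y^2}.
\]
\end{itemize}
In case (P) we have $H_p=H^0(\overline\Sigma,L^p(-D))$,
$\int_\Sigma\omega=\deg L$ and $d_p=p\deg L+O(1)$.

We put $dd^c=\frac i{2\pi}\partial\db$, $\omega_u=\omega+dd^cu$,
$\MA(u)=\omega_u^m/m!$ and $\mu=\omega^m/m!$. Let $\PSH$ be the set of
$\omega$-plurisubharmonic ($\omega$-psh) functions $u\not\equiv-\infty$, with
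the $L^1_{\rm loc}$ topology. Let $\cD$ be the set of $f\in C_c^\infty(X)$ with
$f\le0$. For $f\in\cD$ set $Pf=\sup\{v\in\PSH:v\le f\}$, so that $Pf\in\PSH$ and
$\min f\le Pf\le f$. Define
\begin{equation}\label{eq:F}
\cF(f)=\int_0^1dt\int_{\{P(tf)=tf\}}(-f)\,\MA(tf).
\end{equation}
The rate functions, for potentials and for currents, are
\[
I(u)=\sup\{\cF(f):f\in\cD,\ f\ge u\}\ \text{ if }u\le0,\qquad
I(u)=+\infty\ \text{ otherwise},
\]
\[
J(T)=\inf\{I(u):u\in\PSH,\ \omega_u=T\}.
\]

\subsection{Probabilistic setting}
Let $(S_j)$ be an orthonormal basis of $H_p$ and let $\xi_j$ be independent
standard complex Gaussians. The series $s_p=\sum\xi_jS_j$ converges locally
uniformly almost surely, and its law $\gamma_p$ does not depend on the basis.
Write $Z_p$ for its zero divisor and put $u_p=\frac1p\log|s_p|^2$. Then
$\omega_{u_p}=\frac1p[Z_p]$ by the Poincar\'e--Lelong formula.

If $d_p=O(p^m)$, we also consider the law $\Upsilon_p$ of $\sum\eta_j^pS_j$, for
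an arbitrary orthonormal basis. Here the $\eta^p_j$ are independent and have
densities bounded by a constant $M_0$. For $0<\theta\le1$ consider the following
conditions, with constants independent of $j$ and $p$:
\begin{itemize}
\item[(M$_\theta$)] $\EE|\eta_j^p|^{2\theta d_p}\le(C_0p)^{C_0d_p}$;
\item[(L)] the densities are at least $c_0>0$ on a disc $\{|z|\le r_0\}$,
$r_0>0$.
\end{itemize}
The ensembles of \cite{DLM} satisfy (M$_{1/2}$).

\subsection{Main results}

\begin{theorem}\label{thm:LDP}
Assume {\rm(A)}. The potentials $u_p$ satisfy the LDP in $\PSH$ with speed
$p^{m+1}$ and convex good rate function $I$, which vanishes only at $0$.
Consequently, for every Borel set $\mathcal B$ of closed positive
$(1,1)$-currents with the weak topology,
\[
-\inf_{\mathcal B^\circ}J\le
\varliminf_{p\to\infty}\frac{\log\PP(\frac1p[Z_p]\in\mathcal B)}{p^{m+1}}\le
\varlimsup_{p\to\infty}\frac{\log\PP(\frac1p[Z_p]\in\mathcal B)}{p^{m+1}}\le
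-\inf_{\overline{\mathcal B}}J.
\]
In case {\rm(C)}, for $u\le0$, $-I(u)$ is the Monge--Amp\`ere energy
\[
E(u)=\frac1{(m+1)!}\sum_{j=0}^m\int_Xu\,\omega_u^j\wedge\omega^{m-j}
\]
(equal to $-\infty$ outside the finite energy class). In case {\rm(P)}, for
$u\le0$,
\begin{equation}\label{eq:Dir}
I(u)=-\int_\Sigma u\,\omega+\frac12\int_\Sigma du\wedge d^cu.
\end{equation}
\end{theorem}

For a Borel set $B$ put $\cN_B(T)=\int_BT\wedge\omega^{m-1}/(m-1)!$. Thus
$\cN_B([Z_p])$ is the volume of $Z_p$ in $B$, or the number of zeros in $B$ if
$m=1$. For an open set $U$ define
\[
\Lambda^+(a)=\inf\{J(T):\cN_U(T)\ge a\},\qquad
\Lambda^-(a)=\inf\{J(T):\cN_{\overline U}(T)\le a\}.
\]
These functions $\R\to[0,\infty]$ are monotone and convex, so each has at most
one point of discontinuity. The next theorem is the sharp form of the main
estimate \cite[Theorem 1.5(b)]{DLM}.

\begin{theorem}\label{thm:count}
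Assume {\rm(C)} or {\rm(P)}. Let $U\subset X$ be open, not necessarily
relatively compact, with $\partial U$ of measure zero. At every point of
continuity of the right-hand side,
\[
\lim_{p\to\infty}\frac{\log\PP(\cN_U([Z_p])\ge ap)}{p^{m+1}}=-\Lambda^+(a),
\qquad
\lim_{p\to\infty}\frac{\log\PP(\cN_U([Z_p])\le ap)}{p^{m+1}}=-\Lambda^-(a).
\]
Put $a_0=m\mu(U)$. For all $\delta>0$, with at most two exceptions,
\[
\lim_{p\to\infty}\frac1{p^{m+1}}\log
\PP\Big(\Big|\frac1p\cN_U([Z_p])-a_0\Big|>\delta\Big)
=-\min\{\Lambda^+(a_0+\delta),\Lambda^-(a_0-\delta)\}<0.
\]
\end{theorem}

For a nonempty compact set $K\subset X$, let $\N_K$ be the set of $p\ge1$ for
which some section in $H_p$ has no zero on $K$. For $p\notin\N_K$ the hole
probability of $K$ is zero. Put
\begin{equation}\label{eq:cK}
c(K)=\inf\{J(T):\supp T\cap K=\emptyset\}.
\end{equation}

\begin{theorem}\label{thm:hole}
Assume {\rm(C)} or {\rm(P)}, and let $K$ be any compact set with
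$\N_K\ne\emptyset$.
\begin{itemize}
\item[(a)] We have $c(K)<\infty$ and
\[
\lim_{p\to\infty,\ p\in\N_K}\frac1{p^{m+1}}\log\PP(Z_p\cap K=\emptyset)=-c(K).
\]
\item[(b)] All minimizing sequences in \eqref{eq:cK} converge to the same
current $T_K$. For every test form $\varphi$ and $\delta>0$ there is $c>0$ such
that, for large $p\in\N_K$,
\[
\PP\Big(\big|\big\langle\tfrac1p[Z_p]-T_K,\varphi\big\rangle\big|>\delta
\ \Big|\ Z_p\cap K=\emptyset\Big)\le e^{-cp^{m+1}}.
\]
\item[(c)] Suppose $K=\overline U$, where $U$ is open and has positive upper
Lebesgue density at all but countably many points of $\partial U$. Then for
large $p$ the events $Z_p\cap U=\emptyset$ and $Z_p\cap K=\emptyset$ differ by a
null set.
\end{itemize}
\end{theorem}

\begin{example}
If $m=1$ and $K\ne X$, then $\N_K$ contains all large $p$ (see Section
\ref{sec:cusp}). For $m\ge2$ the restriction to $\N_K$ is necessary. Take
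$K=\R\PP^2\subset\C\PP^2$ and $L=\mathcal O(1)$. Every form of odd degree has a
zero on $K$ by the Borsuk--Ulam theorem, while $z_0^2+z_1^2+z_2^2$ has none.
So $\N_K$ is the set of even numbers.
\end{example}

The bound $e^{-Cp^2}$ of \cite[Corollary 1.6]{DLM} also applies to
neighborhoods of a puncture. There the true order of decay is different.

\begin{theorem}\label{thm:cusp}
Assume {\rm(P)}. Let $U\subset\Sigma$ be an open set which is not dense and
contains a punctured neighborhood of a point of $D$. Then
\[
\log\PP(Z_p\cap U=\emptyset)=-\deg(L)\,p^2\log p+O(p^2).
\]
\end{theorem}

\begin{theorem}\label{thm:univ}
Assume $d_p=O(p^m)$ and {\rm(M$_\theta$)}. Uniformly over $\C^*$-invariant Borel
sets $A\subset H_p$,
\[
\log\Upsilon_p(A)\le\theta\log\gamma_p(A)+O(p^m\log p).
\]
Under {\rm(L)} we also have
$\log\Upsilon_p(A)\ge\log\gamma_p(A)-O(p^m\log p)$.
\end{theorem}

Events defined by the zeros are $\C^*$-invariant. Hence, under (M$_1$) and (L),
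all the statements above about $Z_p$ hold for $\Upsilon_p$ with the same
constants. For every ensemble of \cite{DLM}, the upper bounds in Theorems
\ref{thm:LDP}, \ref{thm:count}, \ref{thm:hole}(a) and \ref{thm:cusp} hold with
half the Gaussian rate. Without an assumption such as (L) there is no matching
lower bound (Remark \ref{rem:L}).

We prove Theorems \ref{thm:count} and \ref{thm:hole} only in cases (C) and (P),
and we do not know whether they hold under (A) alone. We also do not recover the
error term that \cite{WX} gives for smoothly bounded holes in compact curves.

\subsection{Intermediate results: an approach to Theorems \ref{thm:count} and
\ref{thm:hole}}
Theorem \ref{thm:LDP} rests on the asymptotics of a Fredholm determinant
(Proposition \ref{prop:det}). For compact $X$ these are due to Berman and
Boucksom \cite{BB}. Eum \cite{Eum} obtained them on Stein manifolds under a
growth condition on the weight, in order to study determinantal processes. Our
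proof follows the local method of Berman \cite{Ber}, but needs neither
regularity of $Pf$ nor control of it at infinity.

The LDP alone does not give Theorems \ref{thm:count} and \ref{thm:hole}. Its
upper bound involves the closure of the event, and the optimal currents may
charge the boundary of $U$ or $K$. We avoid taking closures by estimating the
energy of the conditional mean of the zero current.

\begin{proposition}\label{prop:bary}
Assume {\rm(C)} or {\rm(P)}. For $p$ in an infinite set of integers, let
$A_p\subset H_p$ be Borel sets with $\gamma_p(A_p)=\exp(-\alpha_pp^{m+1})$,
where $\alpha_p$ is bounded. Put
$\overline T_p=\EE\big[\frac1p[Z_p]\,\big|\,s_p\in A_p\big]$. Fix a compact set
$K_0$ and a bounded $u_*\in\PSH$ with $u_*\le0$. Then there are $\delta_p\to0$
and currents $T_p$ such that
\[
T_p=(1-\delta_p)\overline T_p+\delta_p\,\omega_{u_*}\ \text{ near }K_0,\qquad
J(T_p)\le\alpha_p+o(1).
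\]
\end{proposition}

The proof combines Fekete points, an entropy inequality and a convexity argument
of Donaldson \cite{Don}. The lower bound for holes uses an approximation of
currents by divisors, adapted from Duval--Sibony \cite{DS} and Guedj \cite{Gu}.

\subsection{Organization of the paper}
Section \ref{sec:berg} contains the estimates on Bergman kernels. Theorem
\ref{thm:LDP} is proved in Section \ref{sec:LDP}. Proposition \ref{prop:bary}
and Theorems \ref{thm:count} and \ref{thm:hole} are proved in Section
\ref{sec:exact}. Section \ref{sec:cusp} treats holes at a cusp, and Section
\ref{sec:univ} non-Gaussian ensembles.

\section{Estimates on weighted Bergman kernels}\label{sec:berg}

The letter $C$ denotes constants independent of $p$. We use two standard facts
about $\PSH$. A sequence which is locally bounded above either tends to
$-\infty$ locally uniformly or has a convergent subsequence. For $K$ compact and
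$g$ continuous on $K$, the map $v\mapsto\sup_K(v-g)$ is upper semicontinuous
(Hartogs' lemma).

\subsection{Peak sections}
Under (A), Demailly's theorem \cite[Th\'eor\`eme 5.1]{Dem}, applied to
$L^p\otimes K_X^*$, gives the following. Let $\eps>0$ and $p\ge p_0(\eps)$, and
let $\varphi$ be quasi-psh with $p\omega+dd^c\varphi\ge\frac{\eps p}2\omega$.
For every $\db$-closed $L^p$-valued $(0,1)$-form $\beta$ for which the
right-hand side below is finite, there is $v$ with
\begin{equation}\label{eq:L2}
\db v=\beta,\qquad
\int_X|v|^2e^{-\varphi}dV\le\frac C{\eps p}\int_X|\beta|_\omega^2e^{-\varphi}dV.
\end{equation}

Fix coordinates $z$ centered at a point $x$. For small $r$, let
$\chi_r(z)=\chi(z/r)$ be a cutoff which equals $1$ on $|z|\le r$ and is
supported in $|z|\le2r$.

\begin{lemma}\label{lem:peak}
Given $\eps>0$ there are $R_0,C>0$ with the following property. Let $w\in\PSH$
be bounded with $\omega_w\ge\eps\omega$. Let $p\ge p_0(\eps)$ and
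$r\ge R_0/\sqrt p$, and let $\sigma$ be a holomorphic section of $L^p$ on
$|z|<3r$. Then there is $v$ with $\chi_r\sigma-v\in H_p$, $v(x)=0$ and
\[
\int_X|v|^2e^{-pw}dV\le C\int_{r\le|z|\le2r}|\sigma|^2e^{-pw}dV.
\]
\end{lemma}

\begin{proof}
The function $\ell=m\chi_r\log(|z|^2/4r^2)$ is nonpositive. It is bounded on
$r\le|z|\le2r$ independently of $r$, and $dd^c\ell\ge-Cr^{-2}\omega$. For large
$R_0$, apply \eqref{eq:L2} with $\varphi=pw+\ell$ and $\beta=\sigma\db\chi_r$,
noting that $|\db\chi_r|^2\le Cp$. The solution is holomorphic near $x$. It
vanishes at $x$ because $e^{-\ell}$ is not integrable there.
\end{proof}

\subsection{On-diagonal estimates}
For $f\in\cD$ put
\[
\|s\|_f^2=\int_X|s|^2e^{-pf}dV,\qquad
B_{p,f}(x)=\sup_{0\ne s\in H_p}\frac{|s(x)|^2}{\|s\|_f^2},\qquad B_p=B_{p,0}.
\]
Near any point $x$ we can choose coordinates and a frame $e$ of $L$ with
\begin{equation}\label{eq:frame}
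|e|_h^2e^{-f}=\exp\big(-Q(z)+O(|z|^3)\big),\qquad dV=(c+O(|z|))\,d\lambda.
\end{equation}
Here $Q$ is a Hermitian form and $\lambda$ is Lebesgue measure. At $x$ we have
$\MA(f)=\pi^{-m}\det Q\,d\lambda$, and $\int_{\C^m}e^{-Q}d\lambda=\pi^m/\det Q$
if $Q\ge0$.

\begin{lemma}\label{lem:diag}
{\rm(a)} On compact sets, $B_{p,f}e^{-pf}\le Cp^m$, uniformly for $f$ bounded in
$C^3$. At a point where $\omega_f\ge0$ we have
$\varlimsup p^{-m}B_{p,f}e^{-pf}dV\le\MA(f)$.

{\rm(b)} $\frac1p\log B_{p,f}\to Pf$ pointwise and in $L^1_{\rm loc}$.
\end{lemma}

\begin{proof}
(a) Write $s=g\,e^{\otimes p}$. Since $Q$ is invariant under $z\mapsto
e^{i\vartheta}z$,
\[
|g(0)|^2\int_{|z|<R/\sqrt p}e^{-pQ}d\lambda\le
\int_{|z|<R/\sqrt p}|g|^2e^{-pQ}d\lambda\le(c^{-1}+o(1))\|s\|_f^2.
\]
Take $R=1$ for the first claim, and let $R\to\infty$ for the second.

(b) By (a), the upper semicontinuous regularization of
$\varlimsup\frac1p\log B_{p,f}$ is $\omega$-psh (or $-\infty$) and at most $f$.
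So it is at most $Pf$. Conversely, let
$w=(1-\eps)Pf-\eps\|f\|_\infty\le f$. On a fixed ball around $x$, the
Ohsawa--Takegoshi theorem \cite{OT} gives a holomorphic $\sigma$ with
$|\sigma(x)|^2=e^{pw(x)}$ and $\int|\sigma|^2e^{-pw}dV\le C$. Lemma
\ref{lem:peak}, with $r$ fixed, gives $B_{p,f}(x)\ge C^{-1}e^{pw(x)}$. Let
$\eps\to0$. Convergence in $L^1_{\rm loc}$ follows by compactness.
\end{proof}

\subsection{Asymptotics of determinants}
Define $\Theta_{p,f}\ge0$ on $H_p$ by
$\|s\|_f^2=\langle(1+\Theta_{p,f})s,s\rangle$. It is the Toeplitz operator with
compactly supported symbol $e^{-pf}-1$, so it is of trace class.

\begin{proposition}\label{prop:det}
For $f\in\cD$ we have $p^{-m-1}\log\det(1+\Theta_{p,f})\to\cF(f)$. The function
$\cF$ is convex, and $\cF(f)>0$ for $f\ne0$.
\end{proposition}

\begin{proof}
Differentiating $\log\det(1+\Theta_{p,tf})$ in $t$ gives
\begin{equation}\label{eq:deriv}
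\log\det(1+\Theta_{p,f})=p\int_0^1dt\int_X(-f)\,B_{p,tf}\,e^{-ptf}dV.
\end{equation}
Let $\Gamma_t=\{P(tf)=tf\}$, a closed set. On $\Gamma_t$ we have
$\omega_{tf}\ge0$, because $tf$ touches an $\omega$-psh function from above.
For $t<t'$, the function $w=\frac t{t'}P(t'f)$ satisfies
\[
w\le tf,\qquad w=tf\ \text{ on }\Gamma_{t'},\qquad\omega_w\ge(1-t/t')\omega.
\]
In particular $\Gamma_{t'}\subset\Gamma_t$. By Lemma \ref{lem:diag},
\begin{equation}\label{eq:up}
\varlimsup p^{-m}B_{p,tf}\,e^{-ptf}dV\le1_{\Gamma_t}\MA(tf)
\quad\text{everywhere}.
\end{equation}

We claim that at each Lebesgue density point $x$ of $\Gamma_{t'}$, $t'>t$,
\begin{equation}\label{eq:low}
\varliminf p^{-m}B_{p,tf}\,e^{-ptf}dV\ge\MA(tf).
\end{equation}
Use \eqref{eq:frame} for $tf$. The form $Q$ is positive definite, since
$\omega_{t'f}\ge0$ at $x$. The functions
$v_p(\zeta)=p\,(w-tf)(\zeta/\sqrt p)$ are nonpositive and satisfy
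$dd^cv_p\ge-C\,dd^c|\zeta|^2$. In each ball they vanish outside a set whose
measure tends to $0$. By compactness, $v_p\to0$ in $L^1_{\rm loc}(\C^m)$.

Now recall that if psh functions $\varphi_p$ converge in $L^1_{\rm loc}$ to a
smooth function $\varphi$, then $e^{-\varphi_p}\to e^{-\varphi}$ in
$L^1_{\rm loc}$ \cite[Theorem 0.2]{DK}. Hence $e^{-v_p}\to1$ in
$L^1_{\rm loc}$. Apply Lemma \ref{lem:peak} with $\sigma=e^{\otimes p}$ and
$r=R/\sqrt p$. Since $w\le tf$, we get $s\in H_p$ with
$|s(x)|^2e^{-ptf(x)}=1$ and
\[
\varlimsup\,(p^m/c)^{1/2}\|s\|_{tf}\le\Big(\int_{\C^m}e^{-Q}d\lambda\Big)^{1/2}
+C\Big(\int_{|\zeta|\ge R}e^{-Q}d\lambda\Big)^{1/2},
\]
where $C$ does not depend on $R$. Letting $R\to\infty$ proves \eqref{eq:low}.

For each $x$, at most one $t$ satisfies
$x\in\Gamma_t\setminus\bigcup_{t'>t}\Gamma_{t'}$. So the bounds \eqref{eq:up}
and \eqref{eq:low} agree for almost every $(t,x)$. By Lemma \ref{lem:diag}(a),
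dominated convergence applies to \eqref{eq:deriv} and gives the limit.

The Gram determinant of $S_1,\dots,S_n$ for $\|\cdot\|_f$ equals
\[
\frac1{n!}\int_{X^n}|\det S_i(x_j)|^2e^{-p\sum f(x_j)}dV^{\otimes n},
\]
which is log-convex in $f$. Letting $n\to d_p$ and then $p\to\infty$ shows that
$\cF$ is convex. Finally, for small $t$ we have $\Gamma_t=X$ and
$\omega_{tf}>0$, so $\cF(f)>0$ for $f\neq0$.
\end{proof}

\section{Proof of Theorem \ref{thm:LDP}}\label{sec:LDP}

\subsection{The large deviation principle}
For $f\in\cD$ put $\Theta=\Theta_{p,f}$ and $q(s)=\int|s|^2(e^{-pf}-1)dV$. In a
basis of eigenvectors of $\Theta$ we have $q(s_p)=\sum\lambda_j|\xi_j|^2$. Hence
$\EE e^{-tq(s_p)}=\det(1+t\Theta)^{-1}$ for $t\ge0$.

\smallskip\noindent\textbf{Step 1: local upper bound.}
If $u_p\le f+\eps$ on $\supp f$, then $q(s_p)\le C_fe^{p\eps}$. By Markov's
inequality this has probability at most
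$e^{C_f}\det(1+e^{-p\eps}\Theta)^{-1}$. By Lemma \ref{lem:diag}(a),
\[
\log\frac{\det(1+\Theta)}{\det(1+e^{-p\eps}\Theta)}\le
p\eps\tr\frac\Theta{1+\Theta}=p\eps\int(e^{-pf}-1)B_{p,f}\,dV\le C_f\,\eps p^{m+1}.
\]
Therefore
\begin{equation}\label{eq:ub}
\varlimsup p^{-m-1}\log\PP(u_p\le f+\eps\text{ on }\supp f)\le-\cF(f)+C_f\,\eps.
\end{equation}
Next, let $K$ be compact and $K'$ a compact neighborhood of $K$. Then
$\sup_K|s|^2\le Cp^m\int_{K'}|s|^2dV$ and $\EE\int_{K'}|s_p|^2dV\le Cp^m$. Also
$\EE\exp(\frac12\sum\lambda_j|\xi_j|^2)\le2$ whenever $\lambda_j\ge0$ and
$\sum\lambda_j\le1$. So for all $p$ and $t>0$,
\begin{equation}\label{eq:tail}
\PP\big(\sup\nolimits_K|s_p|^2>C_Kp^{2m}t\big)\le2e^{-t/2}.
\end{equation}
It follows that for $u\in\PSH$ and $a<I(u)$ there is an open set $W\ni u$ with
\begin{equation}\label{eq:locub}
\varlimsup p^{-m-1}\log\PP(u_p\in W)\le-a.
\end{equation}
Indeed, if $u\le0$, use \eqref{eq:ub} and Hartogs' lemma. Otherwise choose
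$K$ and $\eps>0$ such that $W=\{v:\int_K(v-\eps)^+dV>0\}$ contains $u$, and use
\eqref{eq:tail}.

\smallskip\noindent\textbf{Step 2: exponential tightness.}
Let $(K_j)$ be an exhaustion by compact sets with nonempty interior. Apply
\eqref{eq:tail} to $K_j$ with $t=e^{jp}$. We get constants $C_j$ such that
$\sup_{K_j}u_p\le C_j$ for all $j$, outside an event of probability at most
$2\sum_j\exp(-e^{jp}/2)$. Take $0\ne f\in\cD$ supported in $K_1$ with $f\ge-1$.
By \eqref{eq:ub}, the event $\sup_{K_1}u_p<-M$ has rate at least $\cF(Mf)$. By
convexity, $\cF(Mf)\ge M\cF(f)$ for $M\ge1$. The conditions
$\sup_{K_j}v\le C_j$ and $\sup_{K_1}v\ge-M$ define a compact subset of $\PSH$,
so the laws of $u_p$ are exponentially tight.

\smallskip\noindent\textbf{Step 3: lower bound.}
The probability measure $\gamma_{p,f}=\det(1+\Theta)e^{-q}\gamma_p$ is the law
of the Gaussian section associated with $\|\cdot\|_f$. Under it,
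$|s_p(x)|^2/B_{p,f}(x)$ has the law of $|\xi_1|^2$ whenever $B_{p,f}(x)>0$. So
the expectation of $\int_K|u_p-\frac1p\log B_{p,f}|\,dV$ is $O(1/p)$. By Lemma
\ref{lem:diag}(b), $u_p\to Pf$ in $\gamma_{p,f}$-probability. Since $q\ge0$, we
have $\gamma_p\ge\gamma_{p,f}/\det(1+\Theta)$. Thus, for every open set
$W\ni Pf$,
\begin{equation}\label{eq:lb}
\varliminf p^{-m-1}\log\PP(u_p\in W)\ge-\cF(f).
\end{equation}
Now let $u\in\PSH$ with $u\le0$. The function $-u$ is nonnegative and lower
semicontinuous, so it is the sum of a series of nonnegative test functions.
Hence there are $f_j\in\cD$ decreasing to $u$. As $u\le Pf_j\le f_j$, we have
$Pf_j\to u$. Also $\cF(f_j)\le I(u)$. So \eqref{eq:lb} gives the lower bound
$-I(u)$ for every neighborhood of $u$.

\smallskip\noindent\textbf{Step 4: conclusion.}
The lower bound shows that $I\ge a$ on the set $W$ in \eqref{eq:locub}, so $I$
is lower semicontinuous. By Steps 1--3 the LDP holds and $I$ is good
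\cite[Lemma 1.2.18]{DZ}. Comparing \eqref{eq:locub} with \eqref{eq:lb} also
gives
\begin{equation}\label{eq:IF}
I(u)=\lim\cF(f_j)\quad\text{whenever }f_j\in\cD,\ f_j\downarrow u.
\end{equation}
Hence $I$ is convex. If $0\ne u\le0$, there is a nonzero $f\in\cD$ with
$f\ge u$, so $I(u)>0$. The LDP for currents follows from the contraction
principle \cite[Theorem 4.2.1]{DZ}.

\subsection{The rate function in cases (C) and (P)}\label{sec:rate}
In case (C), \cite[Theorem A]{BB} states that the limit in Proposition
\ref{prop:det} is $-E(Pf)$. The energy is continuous along decreasing sequences
\cite{BBGZ}, so \eqref{eq:IF} gives $I(u)=-E(u)$ for $u\le0$.

In case (P) we modify potentials near the punctures. For large $R$, define there
\[
\psi_R=\log(y/R)+1-y/R\ \text{ for }y\le R,\qquad\psi_R=0\ \text{ for }y\ge R.
\]
This is a nonpositive $\omega$-psh function of class $C^1$, and it tends to
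$-\infty$ locally uniformly as $R\to\infty$. Let $\omega'\in c_1(L)$ be a
K\"ahler form on $\overline\Sigma$ which equals $\omega$ outside $\{y>R+1\}$,
and let $E'$ be its energy.

Suppose that $u\le0$ is $\omega$-psh outside $\{y\ge R+1\}$, and that
$u\ge\psi_R$ on a circle $\{y=y_1\}$, $y_1<R$, around each puncture. Put
\begin{equation}\label{eq:glue}
\widehat u=\max(u,\psi_R)\ \text{ inside these circles},\qquad
\widehat u=u\ \text{ elsewhere}.
\end{equation}
Then $\widehat u=0$ on $\{y\ge R\}$, and $\widehat u$ is both $\omega$-psh and
$\omega'$-psh.

Denote the right-hand side of \eqref{eq:Dir} by $I_0(u)$. It equals $-E'(u)$ if
$u$ vanishes on $\{y\ge R\}$. Given $f\in\cD$, take circles that separate
$\supp f$ from the punctures, and take $R$ such that $\psi_R\le\min f$ on them.
By maximality, the envelopes of $tf$, $0\le t\le1$, for $\omega$ and for
$\omega'$ are unchanged by \eqref{eq:glue}. So they vanish on $\{y\ge R\}$ and
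coincide. By \eqref{eq:F} and case (C), $\cF(f)=-E'(Pf)=I_0(Pf)$.

Let $f_j\downarrow u$ and $v_j=Pf_j$. Then $I(u)=\lim I_0(v_j)\ge I_0(u)$, by
lower semicontinuity of the Dirichlet integral. Conversely, suppose
$I_0(u)<\infty$. The function $v_j$ has compact support and is $C^{1,1}$
\cite{Ber}, so integration by parts gives
$I_0(u)-I_0(v_j)\ge\int(v_j-u)\,\omega_{v_j}\ge0$. This proves \eqref{eq:Dir}
and completes the proof of Theorem \ref{thm:LDP}.\qed

\smallskip
We note two consequences for later use. In both cases $I$ is nonincreasing on
$\{u\le0\}$, and
\begin{equation}\label{eq:shift}
I(u-\eps)=I(u)+\eps\mu(X)\qquad(u\le0,\ \eps\ge0).
\end{equation}
In case (P) we have
$|\int\chi\,(T-\omega)|^2\le2J(T)\int d\chi\wedge d^c\chi$ for test functions
$\chi$. There are cutoffs $\chi_n\uparrow1$ whose Dirichlet integrals tend to
$0$. So for $M,\eta>0$ there is a compact set $K_{M,\eta}$ such that
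\begin{equation}\label{eq:mass}
J(T)\le M\quad\Longrightarrow\quad\cN_X(T)=m\mu(X),\quad
\cN_{K_{M,\eta}}(T)\ge m\mu(X)-\eta.
\end{equation}
In case (C) this holds with $K_{M,\eta}=X$. In both cases
$\cN_X(\frac1p[Z_p])\le m\mu(X)$.

\section{Exact rates on compact manifolds and punctured surfaces}\label{sec:exact}

In this section we assume (C) or (P). For large $p$ we have $B_p>0$ everywhere.
By \cite[Theorems 4.1.1 and 6.1.1]{MM} and \cite[Corollary 1.4]{AMM},
\begin{equation}\label{eq:TYZ}
p^{-m}B_p\,dV\to\mu\ \text{ in }C^\infty_{\rm loc},\qquad
\sup\nolimits_XB_p\le Cp^{m+1/2}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:bary}}
Write $A=A_p$ and $d=d_p$. Let $\nu=\gamma_p(\,\cdot\mid A)$ and
$\bar u=\EE_\nu u_p$. Then $\bar u\in\PSH$ and $\omega_{\bar u}=\overline T_p$.

\smallskip\noindent\textbf{Step 1.}
We find an orthonormal basis $(S_j)$ and numbers $b_j\ge0$ with
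\begin{equation}\label{eq:FS}
\sum e^{-b_j}|S_j|^2\le e^{p\bar u},\qquad
\sum b_j\le\alpha_pp^{m+1}+O(p^m\log p).
\end{equation}
At each point, $|s_p(x)|^2=B_p(x)|\xi|^2$, where $\xi$ is a standard Gaussian
under $\gamma_p$. We have $\EE(|\xi|+|\xi|^{-1})\le3$ and
$\EE e^{|\xi|^2/2}=2$. By Jensen's inequality, both
$\EE_\nu\big|\log|\xi|^2\big|$ and $\EE_\nu|\xi|^2$ are at most
$M:=2\log(3/\gamma_p(A))=O(p^{m+1})$. Hence
\begin{equation}\label{eq:ubar}
e^{-M}B_p\le e^{p\bar u}\le MB_p.
\end{equation}

For any basis of $H_p$, the function
$|\det S_j(x_i)|^2\prod e^{-p\bar u(x_i)}$ on $X^d$ is therefore bounded. Choose
$(x_1,\dots,x_d)$ at which it is at least half its supremum. Let
$\ell_1,\dots,\ell_d$ be a basis with $\ell_i(x_j)=0$ for $j\ne i$ and
$|\ell_i(x_i)|^2=e^{p\bar u(x_i)}$. By Cramer's rule,
$|\ell_i|^2\le2e^{p\bar u}$ on $X$. Let $\Delta$ be the Gram determinant of the
$\ell_i$.

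Write $s_p=\sum z_i\ell_i$, so that
$\log|z_i|^2=p\,u_p(x_i)-p\,\bar u(x_i)$. Then
\[
\EE_\nu\log|z_i|^2=0,\qquad\EE_\nu\big|\log|z_i|^2\big|\le2M.
\]
In the coordinates $z$, the density of $\nu$ is at most
$\pi^{-d}\Delta/\gamma_p(A)$. The function
\[
k(z)=\frac1{4\pi M|z|^2}\exp\Big(-\frac{|\log|z|^2|}{2M}\Big)
\]
is a probability density on $\C$. The relative entropy of $\nu$ with respect to
$\prod k(z_i)\,d\lambda$ is nonnegative, so
\[
\log\frac{\Delta}{\pi^d\gamma_p(A)}\ge\sum_i\EE_\nu\log k(z_i)\ge-d\log(4\pi eM).
\]
By the singular value decomposition, $\sum|\ell_i|^2=\sum\lambda_j|S_j|^2$ for
some orthonormal basis $(S_j)$, with $\prod\lambda_j=\Delta$. By
\eqref{eq:ubar}, $\sum\lambda_j=\sum\|\ell_i\|^2\le2Md^2$. The numbers
$b_j=\log(2Md^2/\lambda_j)$ satisfy \eqref{eq:FS}.

\smallskip\noindent\textbf{Step 2: case (C).}
Put
\[
w_t=\frac1p\log\sum e^{-tb_j}|S_j|^2,\qquad g=\frac{\sum b_j|S_j|^2}{pB_p}.
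\]
Then $w_1\le\bar u$, and $w_0-tg\le w_t\le w_0$ for $t\ge0$. The function
$w_{\operatorname{Re}\zeta}(x)$ is $\omega$-psh jointly in $(x,\zeta)$. By
\eqref{eq:TYZ} and \eqref{eq:FS}, $w_0\to0$ in $C^2_{\rm loc}$, and on any fixed
compact set $K_1$,
\begin{equation}\label{eq:g}
\int_{K_1}g\,d\mu\le(1+o(1))\,p^{-m-1}\sum b_j\le\alpha_p+o(1).
\end{equation}
Choose positive $\delta_p\to0$ with $dd^cw_0\le\delta_p\omega$. The functions
$v_t=(1-\delta_p)(w_t-w_0)$ are again jointly $\omega$-psh, and
$-tg\le v_t\le0$. The energy is convex along such a family
\cite[Proposition 6.2]{BBGZ}, and $E(v)\ge\int v\,\MA(v)$ by concavity. Hence,
for $0<t\le1$,
\[
E(v_1)\ge\frac{E(v_t)}t\ge-\int g\,\MA(v_t).
\]
As $t\to0$, $v_t\to0$ uniformly, so $\MA(v_t)\to\mu$. With \eqref{eq:g} this
gives $I(v_1)\le\alpha_p+o(1)$.

By \eqref{eq:ubar} and \eqref{eq:TYZ}, $\bar u\le\eps_p$ on $X$ for some
positive $\eps_p\to0$. The function
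\[
u'=(1-\delta_p)(\bar u-\eps_p)+\delta_pu_*
\]
is nonpositive and $\omega$-psh, and $u'\ge v_1-o(1)$. By \eqref{eq:shift},
$I(u')\le\alpha_p+o(1)$. Take $T_p=\omega_{u'}$.

\smallskip\noindent\textbf{Step 3: case (P).}
Around each puncture fix an annulus that separates it from $K_0$. By
\eqref{eq:g}, the functions $w_1$ are bounded in $L^1$ on these annuli,
uniformly in $p$. So each annulus contains a concentric circle, depending on
$p$, on which $w_1\ge-C_1$, with $C_1$ independent of $p$. To see this, apply
the Riesz decomposition on a smaller annulus, use
$\log|z-\zeta|\ge\log\big||z|-|\zeta|\big|$, and average over the radius $|z|$.

Fix $R$, independent of $p$, with $\psi_R\le-C_1-\|u_*\|_\infty-1$ on the
annuli. Let $K_1=\Sigma\setminus\{y>R+2\}$. Define $v_t$ and $u'$ as in Step 2,
requiring $dd^cw_0\le\delta_p\omega$ only on $K_1$. For large $p$, the gluing
\eqref{eq:glue} applies to $u'$ and to $v_t$, $0\le t\le1$.

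The functions $\widehat v_t$ are continuous and jointly $\omega'$-psh on
$\overline\Sigma$. They satisfy $-t\chi g\le\widehat v_t\le0$, where $\chi$ is a
cutoff equal to $1$ outside $\{y>R\}$ and to $0$ on $\{y\ge R+1\}$. The argument
of Step 2, applied to $E'$, gives
$I(\widehat v_1)=-E'(\widehat v_1)\le\alpha_p+o(1)$. Moreover
$\widehat{u'}\ge\widehat v_1-o(1)$ on $\Sigma$, and $\widehat{u'}=u'$ near
$K_0$. Take $T_p=\omega+dd^c\widehat{u'}$.\qed

\subsection{Proof of Theorem \ref{thm:count}}
Let $J(T)<\infty$. If $\cN_U(T)>a$, the same holds in a neighborhood of $T$. If
$\cN_{\overline U}(T)<a$, then by \eqref{eq:mass} $T$ satisfies the open
condition $\cN_{X\setminus\overline U}>m\mu(X)-a$. For $\frac1p[Z_p]$ this
condition implies $\cN_U<a$. So Theorem \ref{thm:LDP} gives the lower bounds
$-\Lambda^+(a+\eta)$ and $-\Lambda^-(a-\eta)$ for every $\eta>0$.

For the upper bounds, let $A_p$ be one of the two events. We may restrict to a
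subsequence along which $\alpha_p\le M-1$ for some $M$. The current
$\EE[Z_p]=p\omega+dd^c\log B_p$ is smooth, so $\cN_{\partial U}([Z_p])=0$ almost
surely. Hence $\cN_U(\overline T_p)\ge a$ for the first event, and
$\cN_{\overline U}(\overline T_p)\le a$ for the second.

Apply Proposition \ref{prop:bary} with $u_*=0$ and $K_0=K_{M,\eta}$. The
measures $B\mapsto\cN_B(T_p)$ and $B\mapsto\cN_B(\overline T_p)$ differ by
$o(1)$ in total variation on $K_0$. By \eqref{eq:mass}, both have mass at most
$\eta+o(1)$ outside $K_0$. Thus $\varliminf\alpha_p\ge\Lambda^+(a-3\eta)$ for
the first event, and $\varliminf\alpha_p\ge\Lambda^-(a+3\eta)$ for the second.
Letting $\eta\to0$ gives the first two limits. The third follows, since the
bounds above also apply to strict inequalities.

Finally, if $J(T_n)\to0$, then $T_n\to\omega$, and by \eqref{eq:mass} no mass is
lost in the limit. So $\cN_U(T_n)$ and $\cN_{\overline U}(T_n)$ tend to $a_0$.
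This shows $\Lambda^\pm(a_0\pm\delta)>0$.\qed

\subsection{Sections without zeros on $K$}
Fix $k\in\N_K$ and $\sigma\in H_k$ without zeros on $K$, scaled so that
$|\sigma|\le1$. Put $Y=\{\sigma\ne0\}$ and $\rho=-\frac1k\log|\sigma|^2\ge0$.
Then $dd^c\rho=\omega$ on $Y$. Also $\rho$ is an exhaustion of $Y$, because in
case (P) $|\sigma|\to0$ at the punctures. So $Y$ is Stein.

\begin{lemma}\label{lem:approx}
Let $u\in\PSH$, $u\le0$, with $\omega_u=0$ near $K$, and let $\eps>0$. For all
large $p\in\N_K$ there is $t_p\in H_p$ with $\|t_p\|\le1$ and
$|t_p|^2\ge e^{p(u-\eps)}$ on $K$.
\end{lemma}

\begin{proof}
We may assume $\eps<1$. It suffices to obtain $u-C\eps$ in place of $u-\eps$,
with $C$ independent of $\eps$.

\smallskip\noindent\textbf{Step 1: a weight.}
The function $\phi=(1-\eps)(u+\rho)$ is psh on $Y$, and it is pluriharmonic
exactly off $S=Y\cap\supp\omega_u$. Choose $M>0$ with $\rho-M<\phi$ on $K$. Put
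$\rho_0=(M+2)/\eps$ and $Y'=\{\rho<\rho_0+1\}$. Note that
$\phi\le(1-\eps)\rho$, so $\phi\le\rho-M-2$ on $\{\rho\ge\rho_0\}$.

Finitely many holomorphic vector fields on $Y$ span the tangent spaces over
$\overline{Y'}$. Composing their flows gives a holomorphic map
$F:Y'\times\mathbb B\to Y$, where $\mathbb B\subset\C^n$ is a small ball, such
that $F(x,0)=x$ and each $F(x,\cdot)$ is a submersion. Let $\phi_\delta(x)$ be
the average of $\phi(F(x,\cdot))$ against a smooth radial bump function which is
positive exactly on the ball of radius $\delta$. Then $\phi_\delta$ is smooth
and psh on $Y'$, and $\phi_\delta\ge\phi$. The inequality is strict on $S\cap
Y'$, since a psh function which is harmonic is pluriharmonic. For small
$\delta$ we have $\phi_\delta=\phi$ near $K$ and
$\phi_\delta\le(1-\eps)\rho+\eps$ on $Y'$.

Define $\psi=\max(\phi_\delta,\rho-M)$ on $Y'$ and $\psi=\rho-M$ on
$\{\rho\ge\rho_0\}$. The two definitions agree on the overlap. The function
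$w=\psi-\rho$, extended by $-M$ to $X$, is continuous and $\omega$-psh. It
satisfies
\[
-M\le w\le\eps\ \text{ on }X,\qquad w=(1-\eps)u-\eps\rho\ge u-C\eps\ \text{ on }K.
\]
The function $g=\psi-\phi\ge0$ is lower semicontinuous on $Y$, and it is
continuous and psh off $S$. It is zero on $K$, positive on $S$, and at least $2$
on $\{\rho\ge\rho_0\}$. So for some $\eta\in(0,\eps)$ the set $\{g\le3\eta\}$ is
a compact subset of $Y\setminus S$. The open set $W=\{g<3\eta\}$ is Stein, with
exhaustion $\rho+1/(3\eta-g)$.

\smallskip\noindent\textbf{Step 2: periods.}
Let $W'\Subset W$ be a smoothly bounded neighborhood of $\{g\le2\eta\}$. Every
class in $H^1(W,\R)$ contains a form $d^cb$ with $b$ pluriharmonic. Indeed, for
a real closed $1$-form $\beta$, solve $\db a=\beta^{0,1}$ on $W$ and take a
multiple of $\operatorname{Im}a$. The image of $H^1(W,\R)$ in the
finite-dimensional space $H^1(W',\R)$ is a rational subspace, and it contains
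the class of $d^c\phi$. So there is a pluriharmonic $b$ with $|b|<\eta/4$ on
$W'$ such that $d^c(\phi+b)$ has rational periods on $W'$.

For a suitable multiple $k'$ of $k$, we then have $e^{k'(\phi+b)}=|G|^2$ with
$G$ holomorphic on $W'$. The section $\tau=G\sigma^{k'/k}$ of $L^{k'}$ satisfies
\[
\tfrac1{k'}\log|\tau|^2=w-g+b\quad\text{on }W'.
\]

\smallskip\noindent\textbf{Step 3: extension.}
Let $\chi\in C_c^\infty(W')$ be a cutoff equal to $1$ near $\{g\le2\eta\}$.
Choose $\eps'\in(0,1)$ with $\eps'\|w\|_\infty\le\eta/4$. For $p=nk'$, apply
\eqref{eq:L2} with $\varphi=p(1-\eps')w$ and $\beta=\tau^n\db\chi$. On
$\supp\db\chi$ we have $|\tau^n|^2e^{-\varphi}\le e^{-3p\eta/2}$, so
\[
\int_X|v|^2e^{-pw}dV\le Ce^{-5p\eta/4}.
\]
Since $v$ is holomorphic near $K$ and $w$ is continuous, the submean inequality
gives $|v|^2\le e^{p(w-\eta)}$ on $K$ for large $p$. On the other hand
$|\tau^n|^2\ge e^{p(w-\eta/4)}$ on $K$. So for large $p$ the section
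$s=\chi\tau^n-v\in H_p$ satisfies $|s|^2\ge e^{p(w-\eta)}$ on $K$ and
$\|s\|^2\le e^{2\eps p}$. Take $t_p=e^{-\eps p}s$.

For the other $p\in\N_K$, fix one section without zeros on $K$, and with
$|\cdot|\le1$, for each residue class modulo $k'$ that meets $\N_K$. Multiply
the sections just constructed by these finitely many sections.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hole}}
(a) Put $u_*=\max(-\rho,-M)$ with $M>\max_K\rho$. This function is bounded and
$\omega_{u_*}=0$ near $K$, so $c(K)<\infty$.

For a symmetric Borel set $B\subset H_p$ and $t\in H_p$ we have
\begin{equation}\label{eq:CM}
\gamma_p(t+B)=e^{-\|t\|^2}\int_B\cosh(2\operatorname{Re}\langle s,t\rangle)\,
d\gamma_p(s)\ge e^{-\|t\|^2}\gamma_p(B).
\end{equation}
Let $u$ and $t_p$ be as in Lemma \ref{lem:approx}, and let
$B=\{s:|s|^2<e^{p(u-\eps)}\text{ on }K\}$. No section in $t_p+B$ vanishes on
$K$. Since $u$ is continuous on $K$, the set
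$\{v\in\PSH:\sup_K(v-u)<-\eps\}$ is an open neighborhood of $u-2\eps$. By
Theorem \ref{thm:LDP}, \eqref{eq:CM} and \eqref{eq:shift},
\[
\varliminf_{p\in\N_K}p^{-m-1}\log\PP(Z_p\cap K=\emptyset)\ge-I(u)-2\eps\mu(X).
\]
This gives the lower bound $-c(K)$.

For the upper bound, let $A_p$ be a compact subset of the hole event carrying at
least half of its probability. By compactness, the sections in $A_p$ have no
zeros in a common neighborhood of $K$. So $\overline T_p$ vanishes near $K$.
Apply Proposition \ref{prop:bary} with the above $u_*$ and with
$K_0\supset K$. The current $T_p$ vanishes near $K$, hence
\begin{equation}\label{eq:min}
c(K)\le J(T_p)\le\alpha_p+o(1).
\end{equation}

(b) Let $u,v\in\PSH$ be such that $\omega_u$ and $\omega_v$ vanish near $K$ and
$I(u),I(v)\le c(K)+\eta$, with $\eta\le1$. Put $w=(u+v)/2$. Then
$I(w)\ge c(K)$, so
\begin{equation}\label{eq:mid}
I(u)+I(v)-2I(w)\le2\eta.
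\end{equation}
We claim that $\|d(u-v)\|^2_{L^2(\omega)}\le C\eta^{\kappa}$, where
$\kappa=2^{1-m}$. In case (P) this follows from \eqref{eq:Dir} and the
parallelogram law.

In case (C), put $\mathbf I(u,w)=\int(u-w)(\MA(w)-\MA(u))\ge0$. For potentials
of finite energy, \cite[Section 1.4 and Lemma 1.9]{BBEGZ} gives
\begin{align*}
\mathbf I(u,w)&\le(m+1)\Big(E(w)-E(u)+\int(u-w)\MA(w)\Big),\\
\|d(u-w)\|^2_{L^2(\omega)}&\le C\,\mathbf I(u,w)^\kappa
\big(\mathbf I(u,0)^{1-\kappa}+\mathbf I(w,0)^{1-\kappa}\big).
\end{align*}
Adding the first inequality for $(u,w)$ and for $(v,w)$ and using
\eqref{eq:mid}, we get $\mathbf I(u,w)\le C\eta$. The first inequality for
$(u,0)$ and $(w,0)$ shows that $\mathbf I(u,0)$ and $\mathbf I(w,0)$ are
bounded. The second inequality now gives the claim. It follows that all
minimizing sequences converge weakly to the same current $T_K$.

Suppose that the conditional estimate fails. Then, for some real test form
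$\varphi$ and along a subsequence, the events
\[
\{Z_p\cap K=\emptyset\}\cap
\big\{\big\langle\tfrac1p[Z_p]-T_K,\varphi\big\rangle>\delta\big\}
\]
have probability $\exp(-(c(K)+o(1))p^{m+1})$. Let $A_p$ be compact subsets
carrying at least half of this probability, and take
$K_0\supset K\cup\supp\varphi$. By \eqref{eq:min}, $(T_p)$ is a minimizing
sequence. Hence $\langle\overline T_p-T_K,\varphi\rangle\to0$. This contradicts
$\langle\overline T_p-T_K,\varphi\rangle\ge\delta$.

(c) Almost surely $s_p$ has no zero at the countably many exceptional points.
Cover $K$ by finitely many open sets $W$, on each of which some $t\in H_p$ has
no zeros. Fix $s\in H_p$ and put $F=-s/t$ on $W$. Suppose that $s+\lambda t$
vanishes at a nonexceptional point $x\in\partial U\cap W$, but nowhere in $U$.
Then $\lambda=F(x)\notin F(U\cap W)$. If $\lambda$ is a regular value of $F$,
then $F(U\cap W)$ has positive upper density at $\lambda$. By Sard's theorem and
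the Lebesgue density theorem, such $\lambda$ form a null set in $\C$. Fubini's
theorem concludes the proof.\qed

\section{Holes at a cusp}\label{sec:cusp}

\subsection{Proof of Theorem \ref{thm:cusp}}
Fix a smooth metric $h_0$ on $L\to\overline\Sigma$ with positive curvature
$\omega_0$. Put
\[
\|s\|_\infty=\max|s|_{h_0^p},\qquad q(s)=\int|s|^2_{h_0^p}\,\omega_0.
\]
The quantities $\|s\|_\infty^2$ and $q(s)$ agree up to factors $e^{Cp}$, and
both are at most $e^{Cp}\|s\|^2$. Suppose $s$ vanishes to order at least $k$ at
each puncture, where $1\le k\le p$. The Schwarz lemma and the formula
$\int_0^\infty e^{-ky}y^{p-2}dy=(p-2)!\,k^{1-p}$ give
\begin{equation}\label{eq:schwarz}
\|s\|^2\le e^{Cp}(p/k)^p\|s\|_\infty^2.
\end{equation}

\smallskip\noindent\textbf{Upper bound.}
Let $\{0<|z|<r\}\subset U$, and write $s_p=z\,g(z)\,1^{\otimes p}$ there. For
large $p$ the bundle $L^p(-D)$ has no base points, so $g(0)\ne0$ almost surely.
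On the hole event, $\log|g|$ is therefore harmonic on $\{|z|<r\}$. The
$\omega_0$-psh function $\frac1p\log(|s_p|^2_{h_0^p}/\|s_p\|_\infty^2)$ has
maximum $0$, so it is bounded in $L^1$ by a constant. The mean value property
then gives $|g(0)|^2\ge e^{-Cp}\|s_p\|_\infty^2$. On the other hand,
\[
\|s_p\|^2\ge2\pi|g(0)|^2\int_{-\log r^2}^\infty e^{-y}y^{p-2}dy
\ge e^{-Cp}p^p|g(0)|^2.
\]
We have $\|s_p\|^2\le p^3$ outside an event of probability at most
$2^{d_p}e^{-p^3/2}$. So, outside this event, a hole forces
$q(s_p)\le\eps_p:=e^{Cp}p^{-p}$.

Let $\lambda_1\le\dots\le\lambda_{d_p}$ be the eigenvalues of $q$ relative to
$\|\cdot\|^2$. Then $\PP(q(s_p)\le\eps_p)\le\prod_j(\eps_p/\lambda_j)$. The
inequality \eqref{eq:schwarz} holds on a subspace of codimension at most
$N(k-1)$. By the min--max principle, $\lambda_j\ge e^{-Cp}(k/p)^p$ for
$j>N(k-1)$. Hence
\[
\sum_j\log\lambda_j\ge-Cp\,d_p-Np\sum_{k\le p}\log(p/k)\ge-Cp^2.
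\]
The hole probability is therefore at most $\exp(-d_p\,p\log p+Cp^2)$.

\smallskip\noindent\textbf{Lower bound.}
Choose a closed disc $\Delta\subset\Sigma\setminus\overline U$. If
$\overline\Sigma$ has genus $\mathsf g$, the Abel--Jacobi image of
$\Delta^{\mathsf g}$ has nonempty interior. So its $n$-fold sum is the whole
Jacobian for large $n$. By Abel's theorem, for large $p$ there is a section
$t_p$ of $L^p(-D)$ whose zeros all lie in $\Delta$. Normalize it by
$\|t_p\|=1$.

Let $|\cdot|_*$ be the metric on $L^p(-D)$ given by $h_0^p$ and a fixed smooth
metric on $\mathcal O(-D)$. Write $\log|t_p|_*^2$ by means of the Green function
of $\omega_0$, which is bounded above, and is bounded on $U\times\Delta$. This
gives $\inf_U|t_p|_*^2\ge e^{-Cp}\max|t_p|_*^2$. By \eqref{eq:schwarz} with
$k=1$, we get $|t_p|^2_*\ge e^{-Cp}p^{-p}$ on $U$.

Every $s\in H_p$ satisfies $\max|s|_*^2\le e^{Cp}\|s\|^2$. So the hole event
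contains $t_p+\{\|s\|^2<\eps_p'\}$, where $\eps'_p=e^{-Cp}p^{-p}$. By
\eqref{eq:CM}, its probability is at least
\[
e^{-2}(\eps_p')^{d_p}/d_p!\ge\exp(-d_p\,p\log p-Cp^2).
\]
Since $d_p=p\deg L+O(1)$, the theorem follows.\qed

\subsection{Cusp forms}
Let $\Sigma=\Gamma\backslash\mathbb H$ have finite area, genus $\mathsf g$,
$N\ge1$ cusps and no elliptic points. Cusp forms of even weight $p$, with the
Petersson product, form the space $H_p$ of a formal square root $L$ of
$K_{\overline\Sigma}(D)$ that satisfies (P); see \cite[Section 4]{DLM}. For even
$p$ our proofs involve only powers of $L^2$, so all the results apply. In
particular, a Gaussian cusp form of weight $p$ has no zeros in a given small
neighborhood of a cusp with probability
\[
\exp\Big(-\frac{2\mathsf g-2+N}2\,p^2\log p+O(p^2)\Big).
\]

\section{Non-Gaussian ensembles}\label{sec:univ}

The idea of comparing with the Gaussian ensemble appears, for Kac polynomials,
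in Butez and Zeitouni \cite{BZ}.

\begin{proof}[Proof of Theorem \ref{thm:univ}]
Identify $H_p$ with $\C^d$, $d=d_p$. Let $A^j\subset\C^{d-1}$ be the set of
$z\in A$ with $z_j=1$ and $|z_i|\le1$ for all $i$. Integrating the Gaussian
density over the set $A\cap\{\max_i|z_i|=|z_j|\le1\}$ gives
\[
\gamma_p(A)\ge(\pi e)^{-d}\,\frac\pi d\,\vol(A^j).
\]
Given $\eta^p_j$, the probability that $\eta^p\in A$ and
$\max_i|\eta^p_i|=|\eta^p_j|$ is at most
\[
\min\big\{1,\ M_0^{d-1}|\eta^p_j|^{2(d-1)}\vol(A^j)\big\}
\le\big(M_0^{d-1}|\eta^p_j|^{2(d-1)}\vol(A^j)\big)^\theta.
\]
Take expectations, use (M$_\theta$) and sum over $j$. This proves the upper
bound. Under (L), the $\C^*$-invariance of $A$ gives
\[
\Upsilon_p(A)\ge c_0^d\vol(A\cap\{\|z\|\le r_0\})
=\frac{(c_0\pi r_0^2)^d}{d!}\,\gamma_p(A).\qedhere
\]
\end{proof}

\begin{remark}\label{rem:L}
Take $X=\C\PP^1$ and $L=\mathcal O(1)$ with the Fubini--Study metric and the
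monomial basis. Let the coefficients be uniformly distributed on
$\{1\le|z|\le2\}$. This ensemble satisfies (M$_1$) and the hypotheses of
\cite{DLM}. The product of the zeros has modulus at most $2$, so the disc
$\{|z|\le2\}$ has hole probability zero for every $p$. Thus (L) cannot be
dropped from the lower bound.
\end{remark}

\end{document}
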